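\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prob}{Problem}
\newtheorem{main}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title{The critical dimension for the regularity of\\ subsonic-sonic potential flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study steady irrotational flows of a compressible gas in $\R^n$ which are subsonic, but may come arbitrarily close to the speed of sound. By means of a $P$-function built on the equipotential hypersurfaces, we prove in every dimension an interior $C^{1,\alpha}$ estimate for the velocity that is independent of the Mach number. In particular, subsonic-sonic limits are classical solutions. We then show that one can take $\alpha=1$ if and only if $n\le 6$. The positive part rests on a Cheng-Yau type gradient estimate, and the counterexample on Pohozaev's theorem for a Lane-Emden equation in the sonic hyperplane.
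\end{abstract}

\section{Introduction}

The velocity potential of a steady, irrotational and isentropic gas flow satisfies
\begin{equation}\label{eq:flow}
\Div\big(\rho(|\nabla\phi|)\nabla\phi\big)=0\quad\text{in }\Omega\subset\R^n,\quad n\ge2.
\end{equation}
Here $\rho(q)$ is the density at speed $q$, and the Mach number $M$ is given by $M^2(q)=-q\rho'(q)/\rho(q)$. We normalize the sonic speed to be $1$. Throughout the paper, $\rho$ is a smooth, positive and nonincreasing function of $q^2\in[0,1]$ with
\begin{equation}\label{eq:gas}
\rho(1)=1,\qquad M<1\ \text{on }[0,1),\qquad M(1)=1,\qquad \kappa:=(M^2)'(1)>0 .
\end{equation}
The standard example is the polytropic gas $\rho=\big(\frac{\gamma+1}{2}-\frac{\gamma-1}{2}q^2\big)^{1/(\gamma-1)}$ with $\gamma>1$, for which $\kappa=\gamma+1$.

Equation \eqref{eq:flow} is elliptic where $|\nabla\phi|<1$, and uniformly subsonic flows are well understood. Flows past a plane profile were constructed by Shiffman \cite{Shi} and Bers \cite{Bers}, and flows past a body in space by Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO}. For nozzles we refer to Xie and Xin \cite{XX} and Du, Xin and Yan \cite{DXY}. The classical estimates for such flows depend on $\sup M$, because the ellipticity in the direction of the flow is lost as $M\to1$.

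\subsection{Motivations and background}

When the incoming speed or mass flux tends to its critical value, $\sup M$ tends to $1$. By compensated compactness, a subsequence of the flows converges to a weak solution of \eqref{eq:flow}, called a subsonic-sonic flow. This was proved in the plane by Chen, Dafermos, Slemrod and Wang \cite{CDSW} and by Xie and Xin \cite{XX}, and in all dimensions by Huang, Wang and Wang \cite{HWW}; see \cite{CHW} for the Euler system. The method gives a bounded velocity and no modulus of continuity.

More is known in the plane, where the potential and the stream function can serve as coordinates. Gilbarg and Shiffman \cite{GS} showed that an interior sonic point of a $C^2$ subsonic-sonic flow lies on a straight sonic line. Wang and Xin constructed Lipschitz subsonic-sonic flows in general nozzles \cite{WX2}, and flows with $C^{1,1}$ speed up to the throat of suitable de Laval nozzles \cite{WX1}. For $n\ge3$ we know of no published interior continuity estimate for the velocity that is independent of $\sup M$.

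\begin{prob}\label{prob}
How regular are subsonic-sonic limit flows in $\R^n$? Which interior estimates for subsonic flows hold uniformly up to the speed of sound?
\end{prob}

\subsection{Main results}

\begin{defn}
A \emph{subsonic flow} in $\Omega$ is a smooth solution of \eqref{eq:flow} with $|\nabla\phi|<1$ at each point. A \emph{limit flow} is a locally uniform limit of subsonic flows.
\end{defn}

Our first result says that the acceleration is H\"older continuous in every dimension.

\begin{main}\label{main1}
Let $n\ge2$. There are $\alpha=\alpha(n)\in(0,1]$ and $C=C(n,\rho)$ such that every subsonic flow in $B_1\subset\R^n$ satisfies
\begin{equation}\label{eq:main}
\|\nabla\phi\|_{C^{1,\alpha}(B_{1/2})}\le C,\qquad
|\nabla^2\phi|\le C\,(1-M^2)^{\frac{\alpha}{1+\alpha}}\quad\text{in }B_{1/2}.
\end{equation}
\end{main}

Applying \eqref{eq:main} to $\phi(rx)/r$ and letting $r\to\infty$ gives a Liouville theorem.

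\begin{cor}
Every subsonic flow in $\R^n$ is affine, even if $\sup|\nabla\phi|=1$ is allowed.
\end{cor}

Theorem \ref{main1} also applies to the limits of subsonic flows constructed in \cite{HWW}.

\begin{cor}\label{cor:limit}
A limit flow in $\Omega$ belongs to $C^{2,\alpha}_{loc}(\Omega)$. If $e=\nabla\phi(x_0)$ is a unit vector, then $\nabla\phi=e$ and $\nabla^2\phi=0$ on the component of $(x_0+e^\perp)\cap\Omega$ that contains $x_0$.
\end{cor}

For instance, consider a limit flow outside a bounded convex body, with $|\nabla\phi|<1$ outside some ball. By the corollary, it has no sonic point away from the body.

Our second result determines the dimensions in which the acceleration is Lipschitz continuous.

\begin{main}\label{main2}
For every $\rho$ satisfying \eqref{eq:gas}, the following hold.
\begin{enumerate}
\item[(A)] If $n\le6$, then \eqref{eq:main} holds with $\alpha=1$.
\item[(B)] If $n\ge7$, there is an axially symmetric limit flow whose velocity is not $C^{1,1}$ in any neighborhood of a certain interior point. Hence \eqref{eq:main} fails for $\alpha=1$.
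\end{enumerate}
\end{main}

These are interior results for subsonic flows and their limits. We do not treat boundary regularity or other weak solutions, and we do not find the best $\alpha$ for $n\ge7$.

\subsection{Strategy of proof}

Put $s=-\log|\nabla\phi|$, and let $K$ be the second fundamental form of the level sets of $\phi$. Near the sonic state, and after a rescaling, $(s,K)$ is close to a solution of
\begin{equation}\label{eq:model}
(vv_\tau)_\tau+\Delta_yv+|K|^2=0,\qquad(\tau,y)\in\R\times\R^{n-1}.
\end{equation}
For $K=0$ this is the transonic small disturbance equation. If $\Lambda$ is large, the $P$-function
\[
P=\frac{|\nabla_yv|^2}{v}+\Lambda\big(v_\tau^2+|K|^2\big)
\]
satisfies $LP\ge cP^2/v$ for a suitable elliptic operator $L$, whatever the dimension. The same holds for the corresponding quantity of the flow itself. The inequality survives division of $P$ by a small power of $v$, and this gives Theorem \ref{main1} on balls where the flow is almost sonic. A separate rigidity theorem shows that a flow which is almost sonic at one point is almost sonic on a ball of definite size.

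The case $\alpha=1$ requires a bound for $P/v$, which is a gradient estimate of Cheng-Yau type \cite{CY}. As in \cite{PQS}, we deduce it from a Liouville property by blowing up. The main point is that the refined Kato inequality, used as in \cite{Yau}, makes $|\nabla_y\log v|^2$ a subsolution when $n-1\le5$.

The function $v=\tau^2g(y)$ solves \eqref{eq:model} with $K=0$ exactly when $-\Delta g=6g^2$ in $\R^{n-1}$. The exponent $2$ is critical for $n=7$. We construct a flow that becomes uniformly sonic after a finite distance. If its velocity were $C^{1,1}$, a monotonicity formula modeled on that of Weiss \cite{Wei} would produce a solution $g>0$ in a ball with zero boundary values, against Pohozaev's theorem \cite{Poh}. This parallels the role of the Sobolev exponent in the extinction of fast diffusion \cite{BH,GK}.

Section \ref{sec:pre} collects the basic identities, and Section \ref{sec:rigid} contains the rigidity theorem. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{sec:grad} and \ref{sec:crit}, respectively.

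\section{Preliminaries}\label{sec:pre}

We write $x=(x_1,y)\in\R\times\R^{d}$ with $d=n-1$. Unless stated otherwise, $c$ and $C$ are positive constants depending on $n$ and $\rho$. For $|\xi|\le1$, set
\[
W(\xi)=\rho(|\xi|)\xi,\qquad a(\xi)=I-M^2(|\xi|)\frac{\xi\otimes\xi}{|\xi|^2}.
\]
Both maps are smooth, and the derivative of $W$ is $\rho a$. This matrix is positive definite for $|\xi|<1$, so $W$ is strictly monotone on the closed unit ball. With $\cA=a^{ij}(\nabla\phi)\partial_i\partial_j$, equation \eqref{eq:flow} reads $\cA\phi=0$. It is invariant under Euclidean motions, under $\phi\mapsto-\phi$, and under the dilations $\phi(rx)/r$.

\begin{lem}\label{lem:weak}
\begin{enumerate}
\item[(1)] Let $\phi$ be a weak solution and $\bar\phi$ a weak supersolution of \eqref{eq:flow} in a bounded open set, both $1$-Lipschitz. If $\phi\le\bar\phi$ on the boundary, then $\phi\le\bar\phi$.
\item[(2)] If subsonic flows $\phi_k$ converge to $\phi$ locally uniformly, then $\nabla\phi_k\to\nabla\phi$ locally in measure, and $\phi$ is a weak solution.
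\end{enumerate}
\end{lem}

\begin{proof}
For (1), test with $(\phi-\bar\phi)_+$. For (2), let $\eta\ge0$ be a cutoff function. The equation for $\phi_k$ and the weak convergence of the gradients give
\[
\int\eta\,\big(W(\nabla\phi_k)-W(\nabla\phi)\big)\cdot(\nabla\phi_k-\nabla\phi)\to0 .
\]
Now use the strict monotonicity of $W$.
\end{proof}

Let $\phi$ be a subsonic flow with $q=|\nabla\phi|>0$, and put
\[
s=-\log q,\qquad\nu=\nabla\phi/q,\qquad V(s)=1-M^2(e^{-s})=\kappa s+O(s^2).
\]
Let $D$ and $\Delta$ be the connection and the Laplacian of the level sets of $\phi$. Let $KX=\nabla_X\nu$ for $X\perp\nu$, and let $Z=Ds$. On tensors tangent to the level sets, $\nabla_\nu$ denotes the derivative along $\nu$ followed by projection onto $\nu^\perp$. A star denotes a contraction with constant coefficients.

\begin{lem}\label{lem:structure}
We have
\begin{gather}
\nabla^2\phi\,\nu=-q\nabla s,\qquad\nabla_\nu\nu=-Z,\qquad\tr K=Vs_\nu,\label{eq:s1}\\
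\nabla_\nu DT-D\nabla_\nu T=Z\otimes\nabla_\nu T+K*DT+Z*K*T,\label{eq:comm}\\
\nabla_\nu K=-K^2-DZ-Z\otimes Z,\label{eq:ric}\\
\nabla_\nu(Vs_\nu)+\Delta s+|Z|^2+|K|^2=0,\label{eq:s}\\
\cA s=-(V'-V)s_\nu^2-(1-V)|Z|^2-|K|^2.\label{eq:As}
\end{gather}
In \eqref{eq:comm}, $T$ is any tangential tensor, and the last term is absent if $T$ is a function.
\end{lem}

\begin{proof}
Differentiating $q^2=|\nabla\phi|^2$ gives the first two identities in \eqref{eq:s1}. The tangential part of $\nabla^2\phi$ is $qK$, so the third identity is $\cA\phi=0$.

For a tangential vector field $X$ we have $[\nu,X]=\nabla_\nu X+\langle Z,X\rangle\nu-KX$. By the Gauss formula, the curvature of the bundle $\nu^\perp$ in the directions $\nu,X$ is bilinear in $\nabla_\nu\nu=-Z$ and $\nabla_X\nu=KX$. This proves \eqref{eq:comm}. Since $\R^n$ is flat, the same formula for $[\nu,X]$, applied to the field $\nu$, gives \eqref{eq:ric}. The trace of \eqref{eq:ric} is \eqref{eq:s}.

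Finally,
\[
\cA s=V\big(\nabla_\nu s_\nu+|Z|^2\big)+\Delta s+s_\nu\tr K,
\]
and \eqref{eq:As} follows from \eqref{eq:s1} and \eqref{eq:s}.
\end{proof}

We also use the Codazzi equation, which says that $DK$ is totally symmetric. With the Gauss equation it gives Simons' identity \cite{Sim} and the Ricci identity in the form
\begin{equation}\label{eq:simons}
\Delta K=D^2\tr K+K*K*K,\qquad\Delta Z=D\Delta s+K*K*Z .
\end{equation}

\section{Rigidity of almost sonic flows}\label{sec:rigid}

This section is devoted to the following result.

\begin{theorem}\label{thm:flat}
For each $\delta>0$ there is $\eps\in(0,1)$ with the following property. If $\phi$ is a subsonic flow in $B_1$ and $|\nabla\phi(0)|\ge1-\eps$, then $|\nabla\phi-\nabla\phi(0)|\le\delta$ in $B_\eps$.
\end{theorem}

First, we show that the sonic state propagates along hyperplanes. The argument adapts Bony's maximum principle \cite{Bony} to a sequence of operators.

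\begin{lem}\label{lem:prop}
Let $\phi_k\to\phi$ be subsonic flows converging locally uniformly in $\Omega$, and let $|e|=1$ and $h\in\R$. Let $\mathcal Z$ be the set of $x\in\Omega$ such that $\phi(x)=h$ and, along a subsequence, $\nabla\phi_k(x_k)\to e$ for some $x_k\to x$. If $x\in\mathcal Z$, then $\mathcal Z$ contains the component of $(x+e^\perp)\cap\Omega$ through $x$.
\end{lem}

\begin{proof}
By \eqref{eq:s1}, any subsonic flow satisfies $|\nabla^2\phi|^2=q^2(s_\nu^2+2|Z|^2+|K|^2)$. Hence \eqref{eq:As} gives $\cA s\le-c|\nabla^2\phi|^2$ where $s$ is small. Differentiating $\cA\phi=0$ gives $|\cA\,\partial_e\phi|\le C|\nabla^2\phi|^2$. Put
\[
U_k=1-\partial_e\phi_k+\Lambda_0s_k\in(0,\infty]
\]
with $\Lambda_0$ large. Wherever $U_k$ is small enough, we have
\begin{equation}\label{eq:U}
\cA_kU_k\le0,\qquad|\nabla\phi_k-e|^2\le2U_k,\qquad\cA_k(\phi_k-h)^2=2V(s_k)q_k^2\le C_0U_k .
\end{equation}
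The function $U(x)=\liminf_{k\to\infty,\,x'\to x}U_k(x')$ is lower semicontinuous. So $\mathcal Z=\{U+(\phi-h)^2=0\}$ is relatively closed.

We claim that if a closed ball $\bar B_r(z)$ meets $\mathcal Z$ only at a point $x_0$ of its boundary, then $x_0-z$ is parallel to $e$. Suppose not, and let
\[
\zeta=\exp(-\beta|x-z|^2)-\exp(-\beta r^2)\le1 .
\]
The matrix $a(e)$ is the projection onto $e^\perp$. Hence, for large $\beta$, there is $m>0$ such that $a^{ij}(e)\zeta_{ij}\ge3m$ on a small closed ball $B\subset\Omega$ centered at $x_0$. Let $\vartheta=m/(2C_0)$. For small $\eps>0$, the function $U+\vartheta(\phi-h)^2-\eps\zeta$ is positive on $\partial B$ and vanishes at $x_0$. So, along a subsequence,
\[
f_k=U_k+\vartheta(\phi_k-h)^2-\eps\zeta
\]
attains its minimum over $B$ at an interior point where $U_k\le2\eps$. If $\eps$ is small, \eqref{eq:U} gives at that point
\[
0\le\cA_kf_k\le2C_0\vartheta\eps-2m\eps<0 .
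\]
This proves the claim.

Let $x$ be close to $\mathcal Z$, and let $x_0\in\mathcal Z$ be a nearest point. By the claim, $x-x_0$ is parallel to $e$. Therefore $\operatorname{dist}(x+v,\mathcal Z)^2\le\operatorname{dist}(x,\mathcal Z)^2+|v|^2$ for $v\perp e$. It follows that the distance cannot increase along a short segment orthogonal to $e$ that starts in $\mathcal Z$. Thus, for $x\in\mathcal Z$, the set $\mathcal Z\cap(x+e^\perp)$ is both open and closed in $(x+e^\perp)\cap\Omega$.
\end{proof}

Next, we upgrade uniform convergence to an affine function. Step 1 below is a Bernstein argument of the kind used by Evans and Smart \cite{ES}, and Step 2 is De Giorgi's iteration.

\begin{lem}\label{lem:eps}
Let $\phi_k$ be subsonic flows on balls exhausting $\R^n$, with $\phi_k\to\lambda x_1$ locally uniformly. Then $\nabla\phi_k\to\lambda e_1$ locally uniformly.
\end{lem}

\begin{proof}
We may assume $0\le\lambda\le1$.

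\textbf{Step 1. If $\lambda=1$, then $\nabla_y\phi_k\to0$ locally uniformly.}
Fix $\delta>0$; the constants in this step may depend on $\delta$. Write $\xi'=\xi-\xi_1e_1$. We claim that if $|\xi|\le1$, $|\xi'|\ge\delta$, and $S$ is a symmetric matrix with $\tr(a(\xi)S)=0$, then
\begin{equation}\label{eq:alg}
|S|^2\le C\big(\mathcal H+|S\xi'|^2\big),\qquad\mathcal H:=\sum_{j\ge2}\langle a(\xi)Se_j,Se_j\rangle .
\end{equation}
By compactness it suffices to show that $S=0$ when the right side vanishes. If $|\xi|<1$, then $Se_j=0$ for $j\ge2$. If $|\xi|=1$, then $Se_j=c_j\xi$ for $j\ge2$. Symmetry gives $c_j=b\,\xi_j$ for some $b$, and $S\xi'=0$ gives $b=0$. In both cases $S$ is a multiple of $e_1\otimes e_1$. Since $a^{11}(\xi)>0$, we get $S=0$.

Drop the index $k$, and put $z=\frac12|\nabla_y\phi|^2$ and $\psi=\phi-x_1$. Suppose $|\psi|\le\eps<\frac12$ on $\bar B_1(x_0)$. Then $z+\psi^2/\eps-|x-x_0|^2$ attains its maximum over $\bar B_1(x_0)$ at an interior point, and $|\nabla z|\le6$ there. Assume $|\nabla_y\phi|\ge\delta$ at this point. We apply \eqref{eq:alg} with $\xi=\nabla\phi$ and $S=\nabla^2\phi$, so that $S\xi'=\nabla z$. This gives
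\[
\cA z\ge\mathcal H-C|\nabla^2\phi||\nabla z|\ge-C .
\]
Moreover $a(\xi)$ dominates the projection onto $\xi^\perp$, so
\[
\cA\psi^2=2\langle a(\xi)(\xi-e_1),\xi-e_1\rangle\ge2\delta^2 .
\]
For small $\eps$ these inequalities contradict maximality. Hence $z(x_0)\le\delta^2/2+\eps$, which proves the assertion.

\textbf{Step 2. Conclusion.}
Let $f=|\nabla\phi_k-\lambda e_1|$ if $\lambda<1$, and $f=1-\partial_1\phi_k$ if $\lambda=1$. Then $f\to0$ locally in measure by Lemma \ref{lem:weak}. Since $f$ is a convex function of $\nabla\phi_k$, it satisfies $\Div(\rho a\nabla f)\ge0$ where $f>0$. Fix $r>0$ and a small $\delta>0$, on which the constants may depend. For large $k$, the speed is bounded away from $1$ on $\{\delta\le f\le2\delta\}\cap B_{2r}$. If $\lambda=1$, this uses Step 1.

Set
\[
l_j=(2-2^{-j})\delta,\qquad r_j=(1+2^{-j})r,\qquad m_j=|\{f>l_j\}\cap B_{r_j}|,
\]
and let $\eta$ be a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Caccioppoli's inequality gives
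\[
\int_{\{f>l_j\}}\eta^2\langle a\nabla f,\nabla f\rangle\le C4^jm_j .
\]
Let $g=\min\{(f-l_j)_+,\,l_{j+1}-l_j\}$. The matrix $a$ is uniformly positive where $\nabla g\ne0$, so $\int|\nabla(\eta g)|^2\le C4^jm_j$. The Sobolev and H\"older inequalities yield
\[
2^{-j-1}\delta\,m_{j+1}^{(n-1)/n}\le C\int|\nabla(\eta g)|\le C2^jm_j .
\]
For large $k$ the number $m_0$ is small, and therefore $m_j\to0$. Thus $f\le2\delta$ in $B_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\mathcal G$ be the set of locally uniform limits of subsonic flows $\phi_k$, defined on balls exhausting $\R^n$, with $\phi_k(0)=0$ and $\nabla\phi_k(0)\to e_1$. By rescaling and Lemma \ref{lem:eps}, it suffices to prove that $\mathcal G=\{x_1\}$.

A diagonal argument shows that $\mathcal G$ is compact. It is invariant under dilations and under $\phi(x)\mapsto-\phi(-x)$. By Lemma \ref{lem:prop}, its elements vanish on $\{x_1=0\}$, and it is invariant under translations along this hyperplane. Let
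\[
\lambda=\min_{\phi\in\mathcal G}\phi(e_1)\in[-1,1].
\]
By invariance, every element of $\mathcal G$ is at least $\lambda x_1$ on $\{x_1>0\}$.

We claim that a minimizer $\phi=\lim\phi_k$ equals $\lambda x_1$ on the slab $\{0\le x_1\le1\}$. If $|\lambda|=1$, then $\phi=\lambda x_1$ on the segment $[0,e_1]$. By the mean value theorem, each point of the segment is a limit of points $x_k$ with $\nabla\phi_k(x_k)\to\lambda e_1$. Lemma \ref{lem:prop} then gives the claim.

If $|\lambda|<1$, we show that $\phi=\lambda x_1$ on all of $\{x_1>0\}$. Otherwise a closed ball in this half-space touches $\{\phi=\lambda x_1\}$ at a single point. Since $a(\lambda e_1)>0$, the function $\zeta$ in the proof of Lemma \ref{lem:prop} can be chosen with $a^{ij}(\lambda e_1)\zeta_{ij}>0$ near that point. For small $\eps$ and large $k$, the function $\phi_k-\lambda x_1-\eps\zeta$ has a local minimum nearby. There $\nabla\phi_k=\lambda e_1+\eps\nabla\zeta$, and so $\cA_k\phi_k\ge\eps\cA_k\zeta>0$. This contradiction proves the claim.

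Blowing up $\phi$ at the origin shows that the set $\mathcal G'$ of elements of $\mathcal G$ equal to $\lambda x_1$ on $\{x_1>0\}$ is not empty. It is compact and invariant under the same dilations and translations. Repeating the argument with a minimizer of $\phi(-e_1)$ over $\mathcal G'$, we find an element of $\mathcal G'$ equal to $\mu x_1$ on $\{x_1<0\}$, for some $\mu$. It is a weak solution, so $W(\mu e_1)=W(\lambda e_1)$ and $\mu=\lambda$.

Thus $\lambda x_1\in\mathcal G$, and Lemma \ref{lem:eps} forces $\lambda=1$. Every element of $\mathcal G$ is $1$-Lipschitz, so it equals $x_1$ on $\{x_1>0\}$. By symmetry it equals $x_1$ everywhere.
\end{proof}

\section{A gradient estimate in every dimension}\label{sec:grad}

We now consider subsonic flows with $s\le s_0$, where $s_0=s_0(n,\rho)\in(0,1)$ is small. We use the notation
\begin{gather*}
\partial=\sqrt\kappa\,\nabla_\nu,\qquad\sigma=V/\kappa=s+O(s^2),\qquad w=\partial s,\\
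R^2=w^2+|K|^2+\frac{|Z|^2}{s},\qquad L=\sigma\partial^2+\Delta+3w\,\partial .
\end{gather*}
Note that $|\nabla^2\phi|\le CR$, and that the dilation $\phi(rx)/r$ multiplies $R$ by $r$. Equation \eqref{eq:s} becomes
\begin{equation}\label{eq:s2}
\sigma\partial w+\sigma'w^2+\Delta s+|Z|^2+|K|^2=0 .
\end{equation}

\begin{theorem}\label{thm:grad}
There is $\theta=\theta(n)\in(0,1)$ such that every subsonic flow in $B_2$ with $s\le s_0$ satisfies $R^2\le Cs^\theta$ in $B_{1/2}$.
\end{theorem}

First, we prove a Bochner type inequality.

\begin{lem}\label{lem:bochner}
There are $\Lambda\ge1$ and $c_0\in(0,1)$, depending only on $n$, such that for $s\le s_0$ the function
\[
P=\frac{|Z|^2}{s}+\Lambda\big(w^2+|K|^2\big)
\]
satisfies $sLP\ge c_0P^2$. Moreover $Ls\le3P$.
\end{lem}

\begin{proof}
Put
\[
Y=s|\partial w|+\sqrt s\,\big(|Dw|+|DK|\big),\qquad N=R^2+Y+|DZ| .
\]
All error terms below are estimated by means of
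\[
|w|,|K|\le R,\qquad|Z|\le\sqrt sR,\qquad|\partial w|\le\frac Ns,\qquad|Dw|,|DK|\le\frac{N}{\sqrt s},\qquad|DZ|,|\partial K|\le CN .
\]
The bound for $\partial K$ comes from \eqref{eq:ric}.

\textbf{Step 1. Equations for $s$, $w$, $K$ and $Z$.}
By \eqref{eq:comm},
\[
\partial Z=Dw+wZ+K*Z=Dw+O(\sqrt sN).
\]
Differentiating the first equality and using \eqref{eq:comm} again, we get
\begin{equation}\label{eq:comm2}
\partial DZ=D^2w+O(RN),\qquad\partial^2Z=D\partial w+O(RN/\sqrt s).
\end{equation}
From \eqref{eq:s2} we have
\begin{equation}\label{eq:Ls}
Ls=2w^2-|K|^2+O(sR^2),
\end{equation}
which gives the last assertion of the lemma.

Applying $\partial$ to \eqref{eq:s2} and using \eqref{eq:comm2}, we find $\sigma\partial^2w+3\sigma'w\partial w+\Delta w=O(RN)$. Next, \eqref{eq:ric} and \eqref{eq:comm2} give $\partial^2K=-\sqrt\kappa\,D^2w+O(RN)$. Since $\tr K=\sqrt\kappa\,\sigma w$, \eqref{eq:simons} gives $\Delta K=\sqrt\kappa\,\sigma D^2w+O(RN)$. The terms with $D^2w$ cancel in $LK$. Hence
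\begin{equation}\label{eq:Lw}
Lw=O(RN),\qquad LK=O(RN).
\end{equation}
Finally, applying $D$ to \eqref{eq:s2} gives
\[
\sigma D\partial w+(\partial w)Z+2wDw+D\Delta s+D|K|^2=O(\sqrt sRN).
\]
By \eqref{eq:simons} and \eqref{eq:comm2}, this means
\begin{equation}\label{eq:LZ}
LZ=wDw-(\partial w)Z-D|K|^2+O(\sqrt sRN).
\end{equation}

\textbf{Step 2. The inequality for $P$.}
It follows from \eqref{eq:Lw} that
\begin{equation}\label{eq:P1}
sL\big(w^2+|K|^2\big)\ge2s^2|\partial w|^2+2s|Dw|^2+2s|DK|^2-CsN^2\ge\tfrac23Y^2-CsN^2 .
\end{equation}
Let $G=|Z|^2/s$. The product rule gives
\[
sLG=L|Z|^2-\frac4s\Big(\sigma w\langle Z,\partial Z\rangle+DZ(Z,Z)\Big)+G\Big(\frac{2\sigma w^2}{s}+2G-Ls\Big).
\]
We insert \eqref{eq:Ls} and \eqref{eq:LZ}, and write $E=DZ-Z\otimes Z/s$. The result is
\begin{align}
sLG&=2|E|^2+2\sigma|\partial Z|^2+G|K|^2-2w\langle Z,Dw\rangle-2|Z|^2\partial w-2\langle Z,D|K|^2\rangle+O(sN^2)\notag\\
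&\ge2|E|^2-4R^2Y-CsN^2 .\label{eq:P2}
\end{align}
By \eqref{eq:s2}, we have $\tr E=-R^2-s\,\partial w+O(sN)$. Also $|DZ|\le|E|+R^2$. If $s_0$ is small, it follows that
\[
N\le C_1(|E|+Y),\qquad C_1=C_1(n).
\]
Combining \eqref{eq:P1} and \eqref{eq:P2} with $\Lambda=\Lambda(n)$ large, we obtain
\[
sLP\ge2|E|^2-4C_1(|E|+Y)Y+\tfrac23\Lambda Y^2-CsN^2\ge|E|^2+Y^2-CsN^2 .
\]
For small $s_0$ the right side is at least $N^2/(4C_1^2)$. Since $P\le\Lambda N$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
Let $\theta=c_0/6$, $Q=s^{-\theta}P$, and
\[
L'=L+\frac{2\theta}{s}\big(\sigma w\,\partial+\langle Z,D\,\cdot\,\rangle\big).
\]
By Lemma \ref{lem:bochner} and concavity, $Ls^\theta\le3\theta s^{\theta-1}P$. Hence
\[
L'Q=s^{-\theta}\big(LP-Q\,Ls^\theta\big)\ge\frac{c_0}{2}\,\frac Ps\,Q .
\]
The function $\eta=1-|x|^2$ satisfies $|L'\eta|\le C\big(1+\sqrt{P/s}\big)$ in $B_1$. At a positive maximum of $\eta^2Q$ over $\bar B_1$ we have $\eta\nabla Q=-2Q\nabla\eta$, and so
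\[
0\ge\frac{L'(\eta^2Q)}{Q}\ge\frac{c_0}{2}\,\eta^2\frac Ps-C\eta\sqrt{\frac Ps}-C .
\]
Thus $\eta^2Q\le\eta^2P/s\le C$ at this point. Since $R^2\le P$, the theorem is proved.
\end{proof}

Next, we derive higher order estimates. They hold on boxes that are thin in the direction of the flow.

\begin{lem}\label{lem:box}
Let $\phi$ be a subsonic flow in $B_1$ with $s\le s_0$, $\phi(0)=0$ and $\nu(0)=e_1$. Put $\eps=s(0)$, and assume that $R^2\le4s$ wherever $s\ge\eps/2$. Regard
\[
\hat\phi=\eps^{-1/2}\phi,\qquad\hat s=\eps^{-1}s,\qquad\hat S=\eps^{-1/2}\nabla_x^2\phi
\]
as functions of $(t,y)=(\eps^{-1/2}x_1,y)$. Then on a box $\{|t|<c,\ |y|<c\}$ we have $\frac12\le\hat s\le2$, and $\hat\phi,\hat s,\hat S$ are bounded in every $C^j$ by constants depending only on $j$, $n$ and $\rho$. In particular $|\nabla^3\phi|\le C$ in $B_{c\sqrt\eps}$.
\end{lem}

\begin{proof}
Let $|x_1|<c\sqrt\eps$ and $|y|<c$, and follow the segment from $0$ to $x$. As long as $\eps/2\le s\le2\eps$, we have $|\nabla\nu|+|s_\nu|\le C\sqrt\eps$ and $|Z|\le C\eps$. Hence $|\nu-e_1|\le Cc\sqrt\eps$ and $|x\cdot\nabla s|\le Cc\eps$. For small $c$ these bounds therefore hold on the whole box. Write $\nu=(\nu_1,\sqrt\eps\,\hat\nu)$, so that $\hat\nu=e^s\nabla_y\hat\phi$. Then $\hat\phi$, $\hat s$ and $\hat\nu$ are uniformly bounded and Lipschitz in $(t,y)$, and $\hat S$ is uniformly bounded.

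In the new variables the coefficients of $\cA$ are
\[
\hat a^{tt}=V/\eps+M^2|\hat\nu|^2,\qquad\hat a^{tj}=-M^2\nu_1\hat\nu_j,\qquad\hat a^{ij}=\delta_{ij}-\eps M^2\hat\nu_i\hat\nu_j .
\]
They are smooth functions of $(\hat s,\nabla_y\hat\phi)$, with bounds independent of $\eps$. Since $\det\hat a=V/\eps\ge c$, the operator is uniformly elliptic. We have $\cA\hat\phi=0$. By \eqref{eq:As}, $\cA\hat s$ is a quadratic form in $\hat S$ whose coefficients are smooth in $(s,\nu)$. Furthermore, by \eqref{eq:s1},
\[
\hat S_{ij}=\partial_{y_i}\partial_{y_j}\hat\phi\quad(i,j\ge2),\qquad\hat S\nu=-q\big(\partial_t\hat s,\sqrt\eps\,\nabla_y\hat s\big).
\]
So $\hat S$ is linear in $(\nabla_y^2\hat\phi,\nabla_{t,y}\hat s)$, again with smooth coefficients.

The interior $W^{2,p}$ and Schauder estimates \cite{GT} now bound $(\hat\phi,\hat s)$ in $C^{2,1/2}\times C^{1,1/2}$ on a smaller box. If $j\ge1$, a bound in $C^{j+1,1/2}\times C^{j,1/2}$ controls $\hat a$ in $C^{j,1/2}$ and $\hat S$ in $C^{j-1,1/2}$. The Schauder estimates then give a bound in $C^{j+2,1/2}\times C^{j+1,1/2}$. The lemma follows by induction.
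\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We show that if the conclusion of Theorem \ref{thm:grad} holds for some $\theta\in(0,1]$, then \eqref{eq:main} holds with $\alpha=\theta/(2-\theta)$.

By Theorem \ref{thm:flat} there are $r_0,\eps_0>0$ such that, on each ball $B_{r_0}(x_0)$ with $x_0\in B_{1/2}$, either $|\nabla\phi|\le1-\eps_0$ everywhere or $s\le s_0$ everywhere. In the first case the equation is uniformly elliptic, and the De Giorgi-Nash and Schauder estimates apply \cite{GT}.

In the second case $R^2\le Cs^\theta$ in $B_{r_0/4}(x_0)$. This gives the second estimate in \eqref{eq:main}, because $\theta/2=\alpha/(1+\alpha)$. Let $x,x'\in B_{r_0/8}(x_0)$ with $s(x')\le s(x)=:\eps$. After dilating the ball of radius $c\eps^{(1-\theta)/2}$ about $x$ to unit size, we can apply Lemma \ref{lem:box}. It gives
\[
|\nabla^3\phi|\le C\eps^{\theta-1}\quad\text{in }B_r(x),\qquad r=c\eps^{1-\theta/2}.
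\]
If $|x-x'|<r$, then
\[
|\nabla^2\phi(x)-\nabla^2\phi(x')|\le C\eps^{\theta-1}|x-x'|\le C|x-x'|^\alpha .
\]
If $|x-x'|\ge r$, the same difference is at most $C\eps^{\theta/2}\le C|x-x'|^\alpha$. A covering argument completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
By Theorem \ref{main1}, the approximating flows converge in $C^2_{loc}$, and \eqref{eq:main} passes to the limit. The rest follows from Lemma \ref{lem:prop}.
\end{proof}

\section{The critical dimension}\label{sec:crit}

\subsection{A Cheng-Yau type estimate in dimensions at most six}

In view of the proof of Theorem \ref{main1}, part (A) of Theorem \ref{main2} is a consequence of the following result.

\begin{theorem}
If $n\le6$, then Theorem \ref{thm:grad} holds with $\theta=1$.
\end{theorem}

\begin{proof}
Call a sequence of subsonic flows \emph{admissible} if they are defined on balls exhausting $\R^n$ and
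\[
s_k\le s_0,\qquad R_k^2\le4s_k,\qquad\phi_k(0)=0,\qquad\nu_k(0)=e_1,\qquad\eps_k:=s_k(0)\to0 .
\]
Suppose the theorem fails along some sequence of flows. Recenter each flow at a maximum point of $(1-|x|)^2R^2/s$ over $\bar B_1$, rotate, and dilate so that $R_k^2(0)=s_k(0)$. Then $R_k^2\le4s_k$ on balls of radii $r_k\to\infty$. Theorem \ref{thm:grad} gives $s_k(0)=R_k^2(0)\le Cr_k^{-2}$, so the new sequence is admissible. It is therefore enough to show that $R_k^2(0)/s_k(0)\to0$ along every admissible sequence.

\textbf{Step 1. The limit system.}
Apply Lemma \ref{lem:box} to an admissible sequence. Since $\partial_t\hat\phi_k=\partial_1\phi_k\to1$, we may use $\tau=\hat\phi_k/\sqrt\kappa$ and $y$ as coordinates on a fixed neighborhood of the origin. In these coordinates $\sqrt{\eps_k}\,\partial$ converges smoothly to $\partial_\tau$, and the metrics of the level sets converge smoothly to $dy^2$. Along a subsequence, $s_k/\eps_k\to v>0$ and $K_k/\sqrt{\eps_k}\to\bar K$ smoothly. For the rest of the proof, $D$ and $\Delta$ act in $y\in\R^d$.

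Dividing \eqref{eq:s2} by $\eps_k$, we get
\begin{equation}\label{eq:limit}
vv_{\tau\tau}+v_\tau^2+\Delta v+|\bar K|^2=0 .
\end{equation}
By \eqref{eq:ric} and \eqref{eq:s1}, we have $\partial K_k=O(\eps_k)$ and $\tr K_k=O(\eps_k^{3/2})$. So $\bar K$ is trace free and independent of $\tau$. By the Codazzi equation, $\Delta\bar K=0$.

The functions
\[
A=\frac{v_\tau^2}{v},\qquad B=|D\log v|^2,\qquad\Gamma=\frac{|\bar K|^2}{v}
\]
are the limits of $w^2/s$, $|Z|^2/s^2$ and $|K|^2/s$, whose sum is $R^2/s$. Let $\mathcal K\subset\R^3$ be the set of the values $(A,B,\Gamma)(0)$, taken over all limits of all admissible sequences. It is compact, by a diagonal argument. Since admissible sequences can be recentered, $\mathcal K$ contains the value of $(A,B,\Gamma)$ at every point of every limit. Thus, if a limit maximizes one coordinate over $\mathcal K$, the corresponding function has a local maximum at the origin. We show that all three maxima are zero.

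\textbf{Step 2. The maximum of $\Gamma$ is zero.}
Suppose it is $\Gamma_0>0$. Then $f=|\bar K|^2-\Gamma_0v$ has a local maximum at the origin. There \eqref{eq:limit} gives the contradiction
\[
0\ge vf_{\tau\tau}+\Delta f=2|D\bar K|^2+\Gamma_0\big(v_\tau^2+|\bar K|^2\big)>0 .
\]
Hence $\bar K=0$ in every limit.

\textbf{Step 3. The maximum of $B$ is zero.}
Suppose it is positive. With $\ell=\log v$, equation \eqref{eq:limit} reads
\[
v\big(\ell_{\tau\tau}+2\ell_\tau^2\big)+\Delta\ell+B=0 .
\]
Let $\mathcal L=v\partial_\tau^2+\Delta+4v\ell_\tau\partial_\tau+2D\ell\cdot D$. Differentiation in $y$ gives $\mathcal L(D\ell)=(\Delta\ell+B)D\ell$. Hence
\[
\tfrac12\mathcal LB=v|D\ell_\tau|^2+|D^2\ell|^2+B\Delta\ell+B^2 .
\]
Let
\[
h=\Delta\ell-\frac{D\ell\cdot DB}{2B}
\]
be the trace of $D^2\ell$ on the orthogonal complement of $D\ell$. This space has dimension $n-2\le4$, so we have the Kato type inequality $|D^2\ell|^2\ge h^2/4$. Consequently
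\[
\tfrac12\mathcal LB-\tfrac12D\ell\cdot DB\ge\tfrac14h^2+Bh+B^2=\big(\tfrac12h+B\big)^2 .
\]
By the strong maximum principle, $B$ is constant near the origin. Then $\Delta\ell=h=-2B$ is a nonzero constant. But the Bochner formula gives
\[
0=\tfrac12\Delta B=|D^2\ell|^2+D\ell\cdot D\Delta\ell=|D^2\ell|^2,
\]
a contradiction. Hence $Dv=0$ in every limit.

\textbf{Step 4. The maximum of $A$ is zero.}
Now $vv_{\tau\tau}=-v_\tau^2$, so $A_\tau=-3v_\tau^3/v^2$. At a maximum of $A$ this forces $v_\tau=0$.
\end{proof}

\subsection{A counterexample in dimensions at least seven}

We turn to part (B) of Theorem \ref{main2}. Let $\Omega=\{0<x_1<1-|y|^2\}$. The following statement is more precise.

\begin{theorem}\label{thm:example}
Let $n\ge7$. There are an axially symmetric limit flow $\phi=x_1+\psi$ in $\Omega$ and a number $x_*\in(0,\frac12]$ such that $\psi=0$ for $x_1\ge x_*$ and
\[
\limsup_{t\to0^+}\,t^{-3}\psi(x_*-t,0)=\infty .
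\]
\end{theorem}

By Taylor's formula, $\nabla\phi$ is then not $C^{1,1}$ near $(x_*,0)$. We begin with a barrier.

\begin{lem}\label{lem:barrier}
There is $\mu>0$ with the following property. For $r>0$ and $z\in\R$, let
\[
b_{r,z}=\mu r^{-2}(z-x_1)_+^3\big(2-|y|^2/r^2\big).
\]
Then $x_1+b_{r,z}$ is a $1$-Lipschitz supersolution of \eqref{eq:flow} in $\{|y|<r,\ x_1>z-r\}$.
\end{lem}

\begin{proof}
By scaling we may take $r=1$. Write $b=b_{1,z}\in C^2$ and $t=(z-x_1)_+\le1$. Then $3\mu t^2\le-\partial_1b\le6\mu t^2$ and $|\nabla_yb|\le2\mu t^3$. So $|e_1+\nabla b|\le1$ for small $\mu$. Moreover $a(e_1+\nabla b)=a(e_1)+O(\mu t^2)$ and $|\nabla^2b|\le C\mu t$. Hence, for small $\mu$,
\[
a^{ij}(e_1+\nabla b)\,b_{ij}\le-2d\mu t^3+C\mu^2t^3\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
\textbf{Step 1. Construction of the flow.}
Fix a small $\eps\le\mu/8$. For $0<\delta<\frac14$, define
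\begin{align*}
\phi^+&=(1-\delta)x_1+\eps\big(1-x_1-|y|^2\big),\\
\phi^-&=(1-\delta)x_1+\max\Big\{0,\ \eps\big(1-|y|^2\big)-\tfrac12x_1+\tfrac18x_1^2\Big\}.
\end{align*}
These functions agree on $\partial\Omega$ and are $(1-\delta)$-Lipschitz on the convex set $\bar\Omega$. The function $\phi^+$ is concave, hence a supersolution. The function $\phi^-$ is the maximum of two subsolutions. Indeed, the second one has speed at most $7/8$ and Hessian $\operatorname{diag}(\frac14,-2\eps,\dots,-2\eps)$, and $\eps$ is small independently of $\delta$.

Modify $\rho$ on $[1-\delta/2,\infty)$ so that the equation becomes uniformly elliptic. Let $\phi_\delta$ be the solution of the Dirichlet problem in $\Omega$ with data $\phi^+$, obtained by convex minimization. Then $\phi^-\le\phi_\delta\le\phi^+$. So $|\phi_\delta(x)-\phi_\delta(x')|\le(1-\delta)|x-x'|$ whenever $x'\in\partial\Omega$. Comparing $\phi_\delta$ with its translates extends this inequality to all pairs of points. Thus $\phi_\delta$ is a subsonic flow for the original $\rho$.

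Let $\phi=x_1+\psi$ be a uniform limit of $\phi_\delta$ as $\delta\to0$. Then $\psi\ge0$ and $\partial_1\psi\le0$. Also $\psi=\eps(1-|y|^2)$ on the flat part of $\partial\Omega$, and $\psi=0$ on the curved part. We extend $\psi$ by zero to $\{x_1>0\}$. By Lemma \ref{lem:weak}, applied to the rotations of $\phi$ and to its reflections in hyperplanes parallel to the axis, $\psi$ is a nonincreasing function of $|y|$.

Let $x_*=\sup\{x_1:\psi(x_1,0)>0\}$. Then $x_*>0$, and comparison with $b_{1,1/2}$ gives $x_*\le\frac12$. Suppose that the conclusion of the theorem is false. Then there is $C_*$ such that the functions
\[
\psi_\lambda(t,y)=\lambda^{-3}\psi(x_*-\lambda t,y)
\]
satisfy
\begin{equation}\label{eq:cubic}
0\le\psi_\lambda\le C_*t_+^3\qquad\text{for }t<x_*/\lambda .
\end{equation}
From now on the constants may depend on $C_*$.

\textbf{Step 2. Nondegeneracy.}
We have $\psi_\lambda(1,0)\ge\mu/8$ for $\lambda<x_*$. Otherwise, comparison with $b_{1,x_*-\lambda/2}$ on $\Omega\cap\{x_1>x_*-\lambda\}$ would give $\psi=0$ for $x_1\ge x_*-\lambda/2$.

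Fix $r\in(0,\frac12)$ with $\mu r^{-2}\ge8C_*$. For small $\lambda$, the inequality
\[
\psi\le\psi(x_*-2\lambda,y)\big|_{|y|=r}+b_{r,x_*-\lambda}
\]
holds on the boundary of $\Omega\cap\{|y|<r,\ x_1>x_*-2\lambda\}$, hence also inside. Evaluating it at $(x_*-\lambda,0)$ and using the monotonicity of $\psi$, we get
\begin{equation}\label{eq:nondeg}
\psi_\lambda\ge\mu/8\qquad\text{for }2\le t<x_*/\lambda,\ |y|\le r .
\end{equation}

\textbf{Step 3. The equation of the blow-ups.}
Put $p_\lambda=\partial_t\psi_\lambda\ge0$ and $J_\lambda=\lambda^{-4}\big(1-W_1(\nabla\phi)\big)$. In the rescaled domain, \eqref{eq:flow} reads
\[
\partial_tJ_\lambda+\Div_y(\rho\nabla_y\psi_\lambda)=0 .
\]
For $\xi=(1-p,\zeta)$ in the closed unit ball, \eqref{eq:gas} and Taylor's formula give
\[
1-W_1(\xi)=\tfrac\kappa2p^2+O(p^3+|\zeta|^2).
\]
The left side is positive for $\xi\ne e_1$. With $F_\lambda=\frac\kappa2p_\lambda^3+|\nabla_y\psi_\lambda|^2$, it follows that
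\begin{equation}\label{eq:J}
J_\lambda=\tfrac\kappa2p_\lambda^2+O(\lambda^2F_\lambda),\qquad
0\le J_\lambda\le C\big(p_\lambda^2+\lambda^2|\nabla_y\psi_\lambda|^2\big),\qquad
J_\lambda p_\lambda+\rho|\nabla_y\psi_\lambda|^2\ge cF_\lambda .
\end{equation}
Let $\eta=\eta(t)\ge0$ be smooth with compact support. Since $\psi_\lambda$ vanishes on the lateral boundary, for small $\lambda$ we have
\begin{equation}\label{eq:energy}
\int\eta\big(J_\lambda p_\lambda+\rho|\nabla_y\psi_\lambda|^2\big)=-\int\eta'J_\lambda\psi_\lambda .
\end{equation}
Use this with $\eta^3$ in place of $\eta$. By \eqref{eq:cubic}, \eqref{eq:J}, Young's inequality and the bound $\lambda^6|\nabla_y\psi_\lambda|^2\le1$, we get
\[
\int\eta^3F_\lambda\le C_\eta\int\eta^2\big(p_\lambda^2+\lambda^2|\nabla_y\psi_\lambda|^2\big)\le\frac12\int\eta^3F_\lambda+C_\eta .
\]
So every sequence $\lambda\to0$ has a subsequence along which $\psi_\lambda\to\Psi$ in $L^m_{loc}$ for all $m<\infty$. We call such a limit a \emph{blow-up}. It satisfies \eqref{eq:cubic} and \eqref{eq:nondeg}, and $p:=\Psi_t\in L^3_{loc}$, $\nabla_y\Psi\in L^2_{loc}$. It vanishes for $y$ outside the ball $\mathcal B=\{|y|^2<1-x_*\}$.

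We claim that
\begin{equation}\label{eq:blowup}
\tfrac\kappa2\,\partial_t(p^2)+\Delta_y\Psi=0\quad\text{in }\R\times\mathcal B .
\end{equation}
Let $\chi$ be a weak limit of $p_\lambda^2$ in $L^{3/2}_{loc}$. Since $\rho\to1$ in measure, \eqref{eq:blowup} holds with $\chi$ in place of $p^2$. Test that equation with $\eta\Psi$, which is allowed after dilating in $y$ and mollifying. This shows that the right side of \eqref{eq:energy} converges to $\int\eta\big(\frac\kappa2\chi p+|\nabla_y\Psi|^2\big)$.

On the set $\{p_\lambda\le1/\lambda\}$, the integrand on the left of \eqref{eq:energy} is at least $(1-C\lambda)\eta F_\lambda$. The complement of this set has measure tending to zero on bounded intervals of $t$, so discarding it does not change any weak limit. Let $\tilde p_\lambda$ equal $p_\lambda$ on this set and $0$ elsewhere. Lower semicontinuity of the Dirichlet integral gives $\limsup\int\eta\tilde p_\lambda^3\le\int\eta\chi p$. Therefore
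\[
\int\eta\,(\tilde p_\lambda^2-p^2)(\tilde p_\lambda-p)\to0 .
\]
Hence $\chi=p^2$, and the claim is proved.

\textbf{Step 4. A monotonicity formula.}
By convexity, $\Psi$ locally minimizes $\int\frac\kappa6|\Psi_t|^3+\frac12|\nabla_y\Psi|^2$ among functions vanishing on $\R\times\partial\mathcal B$. Inner variations in $t$ show that $\int_{\mathcal B}\big(\frac\kappa3p^3-\frac12|\nabla_y\Psi|^2\big)dy$ is constant for almost every $t$. The constant is zero, because $\Psi=0$ for $t<0$. Testing \eqref{eq:blowup} with $\eta\Psi$, we find in the sense of distributions
\[
\frac{d}{dt}\int_{\mathcal B}p^2\Psi=\int_{\mathcal B}p^3+\frac2\kappa\int_{\mathcal B}|\nabla_y\Psi|^2=\frac73\int_{\mathcal B}p^3 .
\]
For $t>0$, define
\[
\mathcal W(t)=t^{-7}\int_{\mathcal B}p^2\Psi-7t^{-9}\int_{\mathcal B}\Psi^3 .
\]
With $z=3\Psi/t$, we obtain
\[
\mathcal W'(t)=\frac{7}{3t^7}\int_{\mathcal B}\big(p^3-p^2z-pz^2+z^3\big)=\frac{7}{3t^7}\int_{\mathcal B}(p-z)^2(p+z).
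\]
By \eqref{eq:cubic}, $\mathcal W$ is bounded below. Hence
\begin{equation}\label{eq:weiss}
\int_0^1t^{-7}\int_{\mathcal B}\Big|\Psi_t-\frac{3\Psi}{t}\Big|^3dy\,dt<\infty .
\end{equation}

\textbf{Step 5. Conclusion.}
The functions $\lambda^{-3}\Psi(\lambda t,y)$ are blow-ups. By a diagonal argument, they converge to a blow-up $\Psi_0$ along a sequence $\lambda\to0$. The integral in \eqref{eq:weiss} is invariant under this scaling, apart from its upper limit. Therefore $t\,\partial_t\Psi_0=3\Psi_0$, that is, $\Psi_0=t_+^3g(y)$.

Here $g\in H^1_0(\mathcal B)\cap L^\infty(\mathcal B)$ is nonnegative, and $g\not\equiv0$ by \eqref{eq:nondeg}. By \eqref{eq:blowup} and elliptic regularity, $g$ is a positive classical solution of
\[
-\Delta g=18\kappa\,g^2\quad\text{in }\mathcal B\subset\R^d,\qquad g=0\quad\text{on }\partial\mathcal B .
\]
Pohozaev's theorem \cite{Poh} states that $-\Delta g=g^m$ has no positive solution in a ball of $\R^d$ with zero boundary values if $d\ge3$ and $m\ge\frac{d+2}{d-2}$. For $m=2$ this condition is $d\ge6$, that is, $n\ge7$. After multiplying $g$ by $18\kappa$ we reach a contradiction, and the proof is complete.
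\end{proof}

\end{document}
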